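\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[hmargin=1.08in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Pone}{\#\mathrm P_1}
\newcommand{\eps}{\varepsilon}

\title[Four-shift circulants and the Ising model]{Hardness of four-shift circulant permanents and of the three-dimensional Ising model without disorder}
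\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that computing the permanent of a circulant with four shifts
and one weight on each shift is complete for Valiant's class \(\Pone\),
when the order is given in unary. Three shifts give a combination of
four determinants, so four is the exact threshold. In particular, no
formula for four arbitrary shifts can be evaluated in polynomial time
unless \(\mathrm{EXP}=\mathrm{NEXP}\). This answers a question left
open by Anwar. Equivalently, the dimer model with translation-invariant
weights is hard on tori of the diamond lattice. We prove the same
completeness for the ferromagnetic Ising model on skew tori of the
cubic lattice, with no field and one coupling in each direction. The
proofs interpolate in the size of the torus and encode a Turing machine
in the Fourier modes of one short cycle.
\end{abstract}
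\maketitle

\section{Introduction}

Let \(P_n\) be the permutation matrix of \(i\mapsto i+1\) on
\(\Z_n=\Z/n\Z\). A circulant with \(k\) shifts is a linear combination
of \(k\) powers of \(P_n\), and the coefficients are its weights. Its
permanent is the partition function of a dimer model on a torus. The
lattice is the honeycomb lattice for \(k=3\) and the diamond lattice
for \(k=4\).

When the shifts are fixed, the permanent satisfies a linear recurrence
in \(n\), by Minc \cite{Minc}; see also Golin, Leung and Wang
\cite{GLW}. The cost for varying shifts was studied by Bernasconi,
Codenotti, Crespi and Resta \cite{BCCR}. Three arbitrary shifts reduce
to determinants \cite{CR,DePoi}. Anwar \cite{Anwar} gives a formula
with four determinants for three shifts and for the shifts
\(0,s,t,s+t\), and shows that other sets of four shifts can require
exponentially many signed determinants. That bound does not decide the
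complexity, since the shifts \(0,1,2,4\) used to prove it have a
transfer matrix of fixed order. He leaves open whether four arbitrary
shifts, with one weight each, admit a formula that can be evaluated in
polynomial time uniformly in the shifts.

There is a parallel question for the Ising model. In two dimensions it
was solved by Onsager and Kaufman \cite{Onsager,Kaufman}, and four
Pfaffians give the partition function of any graph on the torus
\cite{GL}. The hardness theorems of Barahona \cite{Barahona} and Istrail
\cite{Istrail} are often quoted as evidence against such a formula in
three dimensions. Their instances, however, are encoded in couplings
that vary from edge to edge. Similarly, Pak and Yang \cite{PY} encode
instances in the shape of a three-dimensional region to be tiled by
dominoes. These results do not apply to the homogeneous models.
Gottesman and Irani \cite{GI} proved hardness for translation-invariant
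systems whose only input is their size, using interactions built for
the purpose. For the pressure of the infinite cubic Ising model,
analytic obstructions to closed forms are given in \cite{Tu,LLQS}, and
an arithmetic representation is proposed in \cite{LLQS2}.

For each \(n\) there are only polynomially many four-shift permanents,
regarded as polynomials in the weights, and each has polynomial size.
Hence the problem is not NP-hard unless NP has circuits of polynomial
size. The appropriate class is \(\Pone\), the class of counting problems
with unary input introduced by Valiant \cite{Valiant}.

Theorem~\ref{thm:four} shows that the four-shift permanent is complete
for this class, and Theorem~\ref{thm:ising} shows the same for the
cubic Ising model on skew tori. We know of no earlier hardness theorem
for either homogeneous model. Both are deduced from
Theorem~\ref{thm:moments}, on certain moments of a hopping operator.
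Corollaries~\ref{cor:threshold} and~\ref{cor:classes} give the threshold
in the number of shifts and the consequences for Toeplitz and Hankel
matrices. The reductions vary the weights and use a skew period. They do
not settle the case of equal weights, or the Ising model on rectangular
boxes or on the infinite lattice.

\section{Preliminaries}

A function \(f\) belongs to \(\Pone\) if \(f(n)\) is the number of
accepting computations of a nondeterministic polynomial-time Turing
machine on the input \(1^n\). All reductions are polynomial-time Turing
reductions. A problem is \(\Pone\)-hard if every member of \(\Pone\)
reduces to it. It is \(\Pone\)-complete if, in addition, it reduces to a
member of \(\Pone\). Sizes and exponents are written in unary, and
weights in binary. Each reduction calculates exactly in one fixed number
field. We write \([\eps^k]g\) for a coefficient of \(g\), and
\(\Sigma S\) for the sum of the elements of a set \(S\).

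\subsection{}

Suppose that \(g(m)=\sum_{\lambda\in\Omega}p_\lambda(m)\lambda^m\), where
\(\Omega\) is a given set of nonzero numbers and the polynomials
\(p_\lambda\) have degree at most \(k\). Any \((k+1)|\Omega|\)
consecutive values of \(g\) determine the \(p_\lambda\) through a
nonsingular confluent Vandermonde system. As in \cite{Valiant}, we use
such interpolation in reductions. The following form of first-order
perturbation theory identifies the leading coefficients.

\begin{lemma}\label{lem:filter}
Let \(M=M_0+\eps M_1+\cdots\) and \(U=U_0+\eps U_1+\cdots\) be polynomial
matrices. Suppose \(M_0\) is diagonalizable, with spectral projections
\(\Pi_\lambda\). For \(m>k\ge1\),
\[
 [\eps^k]\tr(M^mU)=\sum_{\lambda\ne0}p_\lambda(m)\lambda^m,
 \qquad \deg p_\lambda\le k,\qquad
 [m^k]p_\lambda=\frac{\tr\bigl((\Pi_\lambda M_1\Pi_\lambda)^kU_0\bigr)}
                     {k!\,\lambda^k}.
\]
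\end{lemma}

\begin{proof}
Put \(G=\sum_\lambda\Pi_\lambda/(1-\lambda z)\). The coefficient of
\(\eps^k\) in \((I-zM)^{-1}U\) is the sum of the terms
\(z^rGM_{i_1}G\cdots M_{i_r}GU_i\) with \(i_1,\ldots,i_r\ge1\) and
\(i_1+\cdots+i_r+i=k\). Its polynomial part has degree at most \(k\),
and its poles have order at most \(k+1\). The order \(k+1\) at
\(1/\lambda\) arises only from
\(z^k(1-\lambda z)^{-k-1}(\Pi_\lambda M_1\Pi_\lambda)^kU_0\).
Now take the trace and the coefficient of \(z^m\).
\end{proof}

In our applications the matrices have exponential order and are never
formed. Every nonzero eigenvalue of \(M_0\) will be a sum or product of
polynomially many terms from a known list of bounded length. A set
\(\Omega\) of polynomial size containing these eigenvalues can then be
written down. Thus the trace on the right is computable in polynomial
time from the traces on the left. When the lemma is applied to a power
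\(M^d\), the coefficient of \(\eps\) is
\(\sum_{i=0}^{d-1}M_0^{d-1-i}M_1M_0^i\).

\subsection{}

Let \(q\) be an odd prime, \(\omega=e^{2\pi\mathrm i/q}\) and
\(\delta(a)=|1-\omega^a|\). We have \(\delta(-a)=\delta(a)\), and
\(|1+\omega^a|=\delta(2a)/\delta(a)\) for \(a\ne0\) in \(\Z_q\). Moreover,
\begin{equation}\label{eq:independent}
 \delta(1),\ldots,\delta\bigl(\tfrac{q-1}2\bigr)
 \text{ and the primes other than \(q\) are multiplicatively independent.}
\end{equation}
Indeed, the cyclotomic units \(\delta(a)/\delta(1)\),
\(2\le a\le(q-1)/2\), are independent
\cite[Lemma 8.1 and Theorem 8.2]{Washington}, and \(\delta(1)^2\) has
norm \(q\) in the real cyclotomic field.

We recall the Jordan--Wigner diagonalization on a cycle \cite{LSM}. Let
\(\cF\) have the subsets of \(\Z_q\) as an orthonormal basis. Identify
\(\{x_1<\cdots<x_k\}\subseteq\{0,\ldots,q-1\}\) with
\(|x_1\rangle\wedge\cdots\wedge|x_k\rangle\). Let \(X\) translate a
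subset by one. Let \(B\) send it to the sum of its images under all
injections that add \(0\) or \(1\) to each element. Let \(E\) sum over
all ways to move one element by \(\pm1\) to a vacant place.

Define \(X_k|x\rangle=|x+1\rangle\) for \(x<q-1\), and
\(X_k|q-1\rangle=(-1)^{k-1}|0\rangle\). An element moving between
\(q-1\) and \(0\) passes the other \(k-1\) elements in the exterior
product, so the two signs cancel. On \(k\)-subsets, therefore,
\(X=\bigwedge^kX_k\), \(B=\bigwedge^k(I+X_k)\), and \(E\) is the
derivation induced by \(X_k+X_k^{-1}\). The vectors
\(v_z=q^{-1/2}\sum_xz^{-x}|x\rangle\), where \(z=(-1)^{k-1}\omega^a\),
are orthonormal eigenvectors of \(X_k\) with eigenvalues \(z\). For a
\(k\)-subset \(S\) of \(\Z_q\), let \(\psi_S\) be their exterior product
over \(a\in S\). The \(\psi_S\) form an orthonormal basis of \(\cF\), and
the eigenvalues of \(X,B,E\) on \(\psi_S\) are
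\begin{equation}\label{eq:eigenvalues}
 \omega^{\Sigma S},\qquad
 \prod_{a\in S}\bigl(1+(-1)^{k-1}\omega^a\bigr),\qquad
 (-1)^{k-1}\sum_{a\in S}(\omega^a+\omega^{-a}).
\end{equation}

\subsection{}

A \emph{mode system} \((\cX,\cY,\ell,q)\) consists of two finite sets of
integers closed under negation, an odd integer \(\ell\ge1\), and a prime
\(q\). The set \(\cX\) consists of \(0\) and of integers congruent to
\(2\) modulo \(4\). The nonempty set \(\cY\) consists of odd integers.
The elements of \(\cX\cup\cY\) are called modes, and we require
\(q>100a^2\) for every mode \(a\). We identify the modes with their
residues modulo \(q\).

The space \(\cF^{\otimes L}\) has the subsets of \(\Z_q\times\Z_L\) as
a basis. Let \(\beta_v\) delete the point \(v\) from a subset, giving
zero if it is absent. Let \(Y\) be translation by \((0,1)\), and put
\[
 D=\sum_{x\in\Z_q}\sum_{p\in\Z_L}\beta^*_{(x,p+1)}\beta_{(x,p)} .
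\]
A second basis is given by the \emph{states}
\(\psi_{S_1}\otimes\cdots\otimes\psi_{S_L}\). The \emph{inventory} of a
state records two numbers for every pair \(\pm a\). They are the numbers
of occurrences of its members in the sets \(S_p\) of odd size and in
those of even size. Write \(\Pi_\iota\) for the orthogonal projection
onto the span of the states with inventory \(\iota\).

An inventory has type \((L,w)\) if it prescribes \(\ell(L-w)\) elements
in the odd sets, all from \(\cX\), and \((\ell+1)w\) elements in the even
sets, all from \(\cY\). For such an inventory define the moment
\begin{equation}\label{eq:moment}
 \cM(\iota,j)=\tr\bigl((\Pi_\iota D\Pi_\iota)^{wj}\,Y^{-j}\bigr),
 \qquad w,j\ge1,\quad j\text{ odd},\quad L>2wj,\quad q\nmid L .
\end{equation}

\section{Main results}

\subsection{}

The input of the first problem is an order \(n\), three residues
\(s,t,u\) modulo \(n\), and four rational weights.

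\begin{theorem}\label{thm:four}
Computing
\[
 \per\bigl(a_0I+a_1P_n^s+a_2P_n^t+a_3P_n^u\bigr)
\]
is \(\Pone\)-complete. It remains so when \(0,s,t,u\) are distinct and
generate \(\Z_n\), \(a_1=a_2=1\), and
\(a_0,a_3\in\{1,\ldots,n+1\}\).
\end{theorem}

\subsection{}

For generators \(s,t,u\) of \(\Z_n\), put
\[
 \mathcal I(x,y,z)=\sum_{\sigma\in\{\pm1\}^{\Z_n}}\ \prod_{i\in\Z_n}
 (1+x\sigma_i\sigma_{i+s})(1+y\sigma_i\sigma_{i+t})
 (1+z\sigma_i\sigma_{i+u}).
\]
The underlying graph is the quotient of the cubic lattice by the kernel
of the map \(\Z^3\to\Z_n\) given by \(s,t,u\). Up to an explicit factor,
\(\mathcal I\) is the zero-field Ising partition function on this torus,
with \(x,y,z\) the hyperbolic tangents of the three couplings.

\begin{theorem}\label{thm:ising}
Computing \(\mathcal I(x,y,z)\) from \(n,s,t,u\) and rational
\(x,y,z\in(0,1)\) is \(\Pone\)-complete.
\end{theorem}

\subsection{}

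Each of these two problems will be shown to compute the moments of every
fixed mode system. The program of a Turing machine is stored in the
additive relations among the modes.

\begin{theorem}\label{thm:moments}
For every \(f\in\Pone\) there is a mode system such that \(f\) reduces
to computing its moments \eqref{eq:moment}.
\end{theorem}

A moment is a multiple of the partition function of a two-dimensional
vertex model whose edge labels are sets of modes. Inserting lines that
cannot change any label, and interpolating in their number, lets us
prescribe the labels and their weights. One more application of
Lemma~\ref{lem:filter} then gives the closed sequences of moves in a
rewriting system that simulates the machine.

\section{Applications to structured matrices}

\subsection{}

With the determinant formulas for three shifts,
Theorem~\ref{thm:four} determines the complexity for every fixed number
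of shifts.

\begin{corollary}\label{cor:threshold}
Fix \(k\). The permanent of a rational circulant with at most \(k\)
shifts can be computed in polynomial time if \(k\le3\). For \(k\ge4\)
this is possible if and only if every function in \(\Pone\) can be
computed in polynomial time. The latter condition implies
\(\mathrm E=\mathrm{NE}\) and \(\mathrm{EXP}=\mathrm{NEXP}\).
\end{corollary}

\subsection{}

A translation-invariant weighting of the diamond lattice has one weight
for each of the four edge directions. A torus is a quotient by a group
of translations of finite index, with the index given in unary.

\begin{corollary}\label{cor:classes}
The following problems are \(\Pone\)-hard.
\begin{enumerate}
\item The permanent of a nonnegative integer Toeplitz matrix with seven
nonzero diagonals, or of a Hankel matrix with seven nonzero
anti-diagonals.
\item The dimer partition function of a torus of the diamond lattice
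with positive translation-invariant weights.
\end{enumerate}
\end{corollary}

\section{Proofs}

\subsection{The vertex model}\label{sec:vertex}

Fix a mode system. For an \(\ell\)-subset \(S\) of \(\cX\) and an
\((\ell+1)\)-subset \(T\) of \(\cY\), put
\begin{equation}\label{eq:F}
 F(T,S)=\Bigl(\frac2q\Bigr)^{\ell}
 \prod_{\substack{a,a'\in S\\a<a'}}\delta(a-a')
 \prod_{\substack{b,b'\in T\\b<b'}}\delta(b-b')
 \prod_{\substack{a\in S\\b\in T}}\frac{\delta(a-b)}{\delta(2a-2b)} .
\end{equation}
These are positive elements of \(\Q(\omega,\mathrm i)\). Two sets of
modes \emph{agree up to signs} if they have the same multiset of
absolute values.

A \emph{labelling} of the grid \(\Z^2\) assigns an \(\ell\)-subset of
\(\cX\) to each vertical edge and an \((\ell+1)\)-subset of \(\cY\) to
each horizontal edge. At a vertex with labels \(S\) below, \(S'\) above,
\(T\) on the left and \(T'\) on the right, we require that \(S,S'\) agree
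up to signs, that \(T,T'\) agree up to signs, and that
\begin{equation}\label{eq:conservation}
 \Sigma S+\Sigma T=\Sigma S'+\Sigma T'.
\end{equation}
The vertex has weight \(F(T,S')F(T',S)\). Each line of the grid thus
carries a fixed multiset of modes up to sign. The weight of a
\(\Lambda\)-periodic labelling is the product of its vertex weights over
\(\Z^2/\Lambda\).

\begin{lemma}\label{lem:vertex}
Let \(\Lambda\) be generated by \((L-w,-w)\) and \((j,0)\). Let
\(Z(\Lambda,\iota)\) be the total weight of the \(\Lambda\)-periodic
labellings in which \(L-w\) consecutive vertical lines and \(w\)
consecutive horizontal lines together carry the inventory \(\iota\).
Then
\[
 \cM(\iota,j)=\mu\,Z(\Lambda,\iota),
\]
where \(\mu\) is a positive integer depending only on \(L,w,j\).
\end{lemma}

\begin{proof}
Expand the trace in the basis of states, and put \(k=wj\). A term is a
sequence of \(k\) transitions whose last state is the translate of its
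first by \(j\). A transition changes the sets \((T,S)\) at two adjacent
positions to \((S',T')\), where \(|S'|=|T|-1\) and \(|T'|=|S|+1\). If
\(|T|\) and \(|S|\) had the same parity, the number of elements in odd
sets would change. Their parities therefore differ. Preservation of the
inventory now gives \(|T|=|S|+1\), and shows that \(S,S'\) and \(T,T'\)
agree up to signs. Since \(\beta_x=X^x\beta_0X^{-x}\) on \(\cF\), the sum
over \(x\) in \(D\) vanishes unless \eqref{eq:conservation} holds modulo
\(q\). By the size of \(q\), it then holds in \(\Z\). The entry of \(D\)
in that case is
\begin{equation}\label{eq:entry}
 q\,\langle\psi_{S'},\beta_0\psi_T\rangle\,
 \overline{\langle\psi_S,\beta_0\psi_{T'}\rangle}.
\end{equation}

Regard the transition as an exchange of two tokens, in which a token of
size \(r+1\) moves to the right past one of size \(r\). We claim that
only two sizes occur. Repeat the sequence, with translations, until
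every token is back in its position. The difference of the total
displacements of two tokens is \(L\) times the net number of times that
one has passed the other. Tokens whose sizes are equal or differ by at
least two thus have equal displacements. A token of size \(i+1\) has
displacement at least that of a token of size \(i\). Some exchange
occurs, say of sizes \(r+1\) and \(r\), and for these sizes the
inequality is strict. A token of size at least \(r+2\) would have the
displacement of size \(r\) and at least that of size \(r+1\), which is
impossible. Sizes at most \(r-1\) are excluded in the same way. The total
size is \(\ell L+w\), with \(0<w<L\). Hence there are \(w\) large tokens
of size \(\ell+1\) and \(L-w\) small tokens of size \(\ell\).

For these sizes the factors in \eqref{eq:entry} are known form factors
\cite{Ovchinnikov}. We include the calculation. Write \(s=\omega^a\) for
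\(a\in S\) and \(t=-\omega^b\) for \(b\in T\). Then
\(\langle v_s,v_t\rangle=\frac2q\bigl(1+\frac{s}{t-s}\bigr)\). The number
\(\langle\psi_S,\beta_0\psi_T\rangle
 =\langle\,|0\rangle\wedge\psi_S,\psi_T\rangle\) is the determinant with
these rows and a first row constantly equal to \(q^{-1/2}\). After
subtracting multiples of the first row, Cauchy's determinant formula
gives
\[
 \pm q^{-1/2}\Bigl(\frac2q\Bigr)^\ell\Bigl(\prod s\Bigr)
 \frac{\Delta(s)\Delta(t)}{\prod(t-s)},
\]
where \(\Delta\) is the Vandermonde product and the sign depends only on
\(\ell\). Its modulus is \(q^{-1/2}F(T,S)\). Also
\(t-s=-2e^{\pi\mathrm i(a+b)/q}\cos(\pi(a-b)/q)\), and the cosine is
positive. The phase is therefore a function of \(S\) times a function of
\(T\). Absorbing these into \(\psi_S\) and \(\psi_T\) turns
\eqref{eq:entry} into \(F(T,S')F(T',S)\).

Let \(\mu\) count the sequences of \(k\) exchanges of \(w\) large and
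\(L-w\) small tokens whose final pattern of sizes is the translate of the
initial one by \(j\). It is positive, since we can place the large
tokens apart and advance each by one place \(j\) times. Fix such a
sequence. Lift it to \(\Z\) with period \(L\), and extend it to all times
by translating by \(j\) after every \(k\) exchanges. Translation by \(j\)
maps the large tokens at time \(0\) onto those at time \(k\), shifting
their order by some integer \(v\). The total displacement of \(w\)
consecutive large tokens is then \(wj+vL\). It also equals \(k\), so
\(v=0\). Each large token consequently passes exactly \(j\) small tokens
in each period, and it meets every small token exactly once in all.

Number the small tokens by \(x\in\Z\) from left to right, and the large
tokens by \(y\in\Z\) from right to left. The meetings are the points
\((x,y)\) of \(\Z^2\). The successive meetings of a small token run up a
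vertical line, and those of a large token run to the right along a
horizontal line. Translation by \(L\) acts as \((L-w,-w)\). Translation
by \(j\) in space and \(k\) in time acts as \((j,0)\). A term of the trace
with the given exchanges assigns a set to each token between consecutive
meetings, invariantly under these two translations. These assignments
are exactly the labellings in \(Z(\Lambda,\iota)\), with the same weights.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:four}}

A coefficient of the permanent counts permutations that use each shift a
prescribed number of times. The order, the shifts and these numbers can
be encoded in one integer between \(n\) and a polynomial in \(n\). The
coefficients thus form a function in \(\Pone\), and the permanent is a
sum of polynomially many terms. By Theorem~\ref{thm:moments}, it remains
to compute the moments of a fixed mode system.

Let \(\iota,L,w,j\) be as in \eqref{eq:moment}. Put \(\nu=\ell L+w\),
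\(h=(q+1)/2\), \(d=2qL\) and \(r=dm+1\), where \(m\ge1\). The group
\(\Z_q\times\Z_L\times\Z_r\) is cyclic, of order \(n=qLr\). It is
generated by the distinct nonzero elements
\[
 s=(h,-j,1),\qquad t=(-h,-j,1),\qquad u=(0,1-j,1).
\]
The values allowed in the theorem determine the polynomial
\(\per(a_0I+P_n^s+P_n^t+\eps P_n^u)\). A contributing permutation maps the
moved points with third coordinate \(i\) onto those with third coordinate
\(i+1\). For \(\nu\)-subsets of \(\Z_q\times\Z_L\), let \(M\) sum over the
injections with steps \((\pm h,0)\) of weight one and \((0,1)\) of weight
\(\eps\). It commutes with \(Y\). The coefficient of \(a_0^{n-r\nu}\) in
the permanent is therefore
\begin{equation}\label{eq:per-trace}
 \tr\bigl((MY^{-j})^r\bigr)=\tr\bigl((M^d)^m\,MY^{-j}\bigr).
\end{equation}

We have \(M_0=(X^{-h}B)^{\otimes L}\) and
\(M_1=\sum_{x,p}\beta^*_{(x,p+1)}M_0\beta_{(x,p)}\). By
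\eqref{eq:eigenvalues}, the eigenvalue of \(M_0\) on a state is
\(\prod_p\lambda(S_p)\), where
\[
 \lambda(S)=\prod_{a\in S}\bigl(\omega^{-ha}+(-1)^{|S|-1}\omega^{ha}\bigr).
\]
This number is real. Negating one element preserves it if \(|S|\) is odd
and negates it if \(|S|\) is even. To the modulus, an element \(a\) of an
even set contributes \(\delta(a)\). An element of an odd set contributes
\(\delta(2a)/\delta(a)\), or \(2\) if \(a=0\).

The inventory \(\iota\) thus determines a nonzero modulus. No other
inventory with \(\nu\) elements has this modulus. To see this, use
\eqref{eq:independent} to define a homomorphism \(\chi\) to \(\Z\) by
\(\chi(2)=2\) and
\[
 \chi(\delta(a))=2\quad(a\in\cY),\qquad
 \chi(\delta(a))=-1\quad(0\ne a\in\cX),\qquad
 \chi(\delta(a))=1\quad\text{otherwise}.
\]
Twice a nonzero element of \(\cX\) is not a mode. Hence an element of
\(\cX\) in an odd set, or of \(\cY\) in an even set, contributes \(2\) to
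\(\chi\). Any other element contributes at most \(1\), or makes the
eigenvalue zero. A state with the given modulus therefore has only
elements of the first two kinds. Their multiplicities are read from the
exponents of \(2\) and of \(\delta(a)\) for the nonzero modes \(a\). It
follows that \(\Pi_\iota\) is a spectral projection of \(M_0^d\).

We can write \(\Pi_\iota M_1\Pi_\iota=D'M_0\), where \(D'\) is obtained
from \(\Pi_\iota D\Pi_\iota\) by multiplying the entry for
\((T,S)\to(S',T')\) by \(\lambda(S')/\lambda(T)\). By
\eqref{eq:conservation}, the modes negated in a transition have sum zero.
An even number of them lie in \(\cY\), since only those modes are odd.
Thus \(\lambda\) is constant on each token, and \(D'\) commutes with
\(M_0\). Lemma~\ref{lem:filter}, applied to \eqref{eq:per-trace} with
\(k=wj\), now computes \(\tr\bigl((D')^kM_0Y^{-j}\bigr)\).

Compare a term of this trace with the corresponding term in
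Lemma~\ref{lem:vertex}. Each large token takes part in \(j\) exchanges,
and gives the extra factor \(\lambda(T)^{1-j}=|\lambda(T)|^{1-j}\),
because \(j\) is odd. Suppose a pair \(\pm a\) in \(\cX\) has
multiplicity \(n_a\) in \(\iota\). The vertical cycles of
\(\Z^2/\Lambda\) have equal lengths and are equally represented among
\(L-w\) consecutive vertical lines. So the pair occurs \(n_ak/(L-w)\)
times in the sets \(S'\) at the \(k\) vertices, and \(n_a\) times in the
factor from \(M_0\). If one of these numbers is not an integer, there
are no terms and the moment is zero. Otherwise the total extra factor is
a nonzero number determined by \(\iota\) and \(j\). Dividing by it gives
\(\cM(\iota,j)\). \qed

\subsection{Proof of Theorem~\ref{thm:ising}}

Counting spin assignments with prescribed numbers of disagreeing edges in
the three directions gives the upper bound as before. The values on
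\((0,1)^3\) determine the polynomial \(\mathcal I\) by interpolation. We
show that it computes the moments.

Put \(\nu=\ell L+w\) and \(r=qLm+1\). In the cyclic group
\(\Z_q\times\Z_L\times\Z_r\) take \(s=(1,0,0)\), \(t=(0,1,0)\) and
\(u=(0,-j,1)\). The polynomial \(2^{-n}\mathcal I\) enumerates the edge
sets in which every vertex has even degree. Record the chosen \(u\)-edges
between two layers as a subset of \(\Z_q\times\Z_L\). A chosen edge
\(vv'\) within a layer changes the membership of both \(v\) and \(v'\).
Thus
\[
 2^{-n}\mathcal I=\tr\bigl((M^{qL})^m\,MY^{-j}\bigr),\qquad
 M=z^{\mathcal N}\prod_{vv'}
 \bigl(1+c_{vv'}(\beta_v+\beta_v^*)(\beta_{v'}+\beta_{v'}^*)\bigr).
\]
Here \(\mathcal N\) is the size of the subset, and \(c_{vv'}\) is \(x\)
or \(y\) according to the direction of the edge.

Set \(z=2\), \(x=\eps\) and \(y=\xi\eps\). Then \(M_0=2^{\mathcal N}\),
and one of its eigenspaces is spanned by the \(\nu\)-subsets. The
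compression of \(M_1\) to this space is \(2^\nu(E_L+\xi(D+D^*))\), where
\(E_L\) is the sum of the copies of \(E\) on the \(L\) factors. By
Lemma~\ref{lem:filter} and interpolation in \(\xi\), we can compute the
polynomials
\begin{equation}\label{eq:xy}
 \tr\bigl((E_L+\xi(D+D^*))^m\,Y^{-j}\bigr)\qquad(m\ge1),
\end{equation}
with the trace taken on \(\nu\)-subsets.

On this space \(\Pi_\iota\) is a spectral projection of \(E_L\) for a
nonzero eigenvalue. Indeed, the numbers \(\omega^a+\omega^{-a}\),
\(1\le a\le(q-1)/2\), are linearly independent over \(\Q\) and have sum
\(-1\). Let \(\chi\) be the linear functional with value \(1\) on them
for \(a\in\cX\), value \(-1\) for \(a\in\cY\), and a common value for all
other \(a\), chosen so that \(\chi(2)=1\). The common value has modulus
less than one, by the size of \(q\). By \eqref{eq:eigenvalues}, each
element of a state contributes at most one to \(\chi\) of the eigenvalue.
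Equality holds precisely for elements of \(\cX\) in odd sets and of
\(\cY\) in even sets. A state with the eigenvalue of \(\iota\) has
\(\chi=\nu\), so it has only such elements. Their multiplicities are
determined because the \(\omega^a+\omega^{-a}\) for the nonnegative modes
\(a\) are linearly independent.

Apply Lemma~\ref{lem:filter} to \eqref{eq:xy}, with \(\xi\) as the
parameter and \(k=wj\). We obtain
\(\tr\bigl((\Pi_\iota(D+D^*)\Pi_\iota)^kY^{-j}\bigr)\). Consider
\(\sum_pp|S_p|\) modulo \(L\). It is raised by one under \(D\), lowered
by one under \(D^*\), and lowered by \(j\nu\equiv k\) under \(Y^{-j}\). A
product with \(i\) factors \(D^*\) therefore has trace zero unless
\(L\mid2i\). Since \(2i\le2k<L\), only \(i=0\) contributes, and the trace
is \(\cM(\iota,j)\). Theorem~\ref{thm:moments} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:moments}}

\subsubsection{A rewriting system}

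Fix \(f\in\Pone\) and a sufficiently large integer \(e\ge2\). There is a
nondeterministic Turing machine on a circular tape, moving its head at
every transition, with the following properties. Here \(n\) is large, and
the length \(A\) of the tape is even with \(n^e\le A<(n+1)^e\).
\begin{enumerate}
\item[(a)] All transitions into a given state move the head in the same
direction.
\item[(b)] From the start state, the machine can return to that state
only if the tape was blank. From the blank tape there are exactly
\(f(n)\) computations ending at a first return. They have length
polynomial in \(A\), and end with a blank tape and with the head one cell
to the right of its initial position.
\item[(c)] In these computations two adjacent cells never hold the same
nonblank symbol.
\end{enumerate}
To construct it, check that the first cell is blank, write \(\#\), and
move right over blanks. Halt unless the first nonblank symbol is \(\#\).
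Replace that symbol by \(\$\), move left over blanks, and halt unless the
first nonblank symbol is \(\$\). This test succeeds exactly when the tape
was blank. Then compute \(n\) from \(A\), and simulate the machine for
\(f\) with the same nondeterministic choices. On acceptance erase the
tape and enter the start state in the required cell. For (a), record the
direction of the last move in the state. For (c), tag each nonblank
symbol with the parity of its distance from the first cell.

We simulate this machine by changing one letter at a time, a device also
used in reconfiguration problems \cite{Wrochna}. The tape symbols are the
\emph{passive} letters. The transitions \(\theta\), and the \emph{heads}
\((p,y)\) consisting of a state and a scanned symbol, are \emph{active}
letters. Suppose \(\theta\) applies to the head \(h\), writes \(x'\),
enters \(p'\) and moves right. For passive \(x,y,z\), with \(h'=(p',y)\),
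take the rules
\[
 (1)\ \ x\,h\,y\to x\,\theta\,y,\qquad
 (2)\ \ \theta\,y\,z\to\theta\,h'\,z,\qquad
 (3)\ \ x\,\theta\,h'\to x\,x'\,h'.
\]
For a move to the left take their mirror images. Omit any rule in which
two adjacent letters are the same nonblank symbol. Each rule has the form
\(\rho\colon abc\to ab'c\) with \(b\ne b'\). Add every \(\rho\) as a new
active letter, and let \(\Gamma\) be the set of all letters. By adding an
unused letter, assume that \(|\Gamma|\) is even.

The \emph{arcs} are the ordered pairs \(ab,bc,ab',b'c,a\rho,\rho c\) for
all rules, and all pairs of passive letters other than a repeated
nonblank symbol. The only loop is at the blank. We can therefore identify
the arc \(ab\) with the vector \(e_b-e_a\in\Z^\Gamma\). Let \(\cS\) be the
set of arcs. Let \(\cT\) consist of \(0\) and the vectors \(e_b-e_\rho\)
and \(e_\rho-e_{b'}\) for all rules. Both sets lie in
\(\cE=\{e_b-e_a:a,b\in\Gamma\}\). Put \(\varphi(\sigma)=1\) if the arc
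\(\sigma\) goes from a passive to an active letter, and
\(\varphi(\sigma)=0\) otherwise.

A word \((\sigma_1,\ldots,\sigma_A)\in\cS^A\) is \emph{admissible} if
\(\sum\sigma_i=0\) and \(\sum\varphi(\sigma_i)=1\). Its consecutive arcs
are not required to form a walk. A \emph{move} between admissible words
replaces two cyclically adjacent entries \((\sigma_i,\sigma_{i+1})\) by
\((\sigma_i-\tau,\sigma_{i+1}+\tau)\), where \(0\ne\tau\in\cT\). A
sequence of \(k\ge1\) moves is \emph{closed} if its last word is the first
word rotated one place to the right. Only \(a\rho\) and \(\rho c\) have a
nonzero \(\rho\)-coordinate, so the following table lists all moves.
\[
\begin{array}{l|cc}
 &\tau=e_b-e_\rho&\tau=e_\rho-e_{b'}\\ \hline
 \text{forward}&(ab,bc)\to(a\rho,\rho c)&(a\rho,\rho c)\to(ab',b'c)\\
 \text{backward}&(\rho c,a\rho)\to(bc,ab)&(b'c,ab')\to(\rho c,a\rho)\\
 \text{slide}&(ab,a\rho)\to(a\rho,ab)&(a\rho,ab')\to(ab',a\rho)\\
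 \text{slide}&(\rho c,bc)\to(bc,\rho c)&(b'c,\rho c)\to(\rho c,b'c)
\end{array}
\]
Inspection of the rules shows that each forward replacement preserves the
sum of \(\varphi\) on its two arcs. Call \(\tau\), and the moves using it,
\emph{marked} if \(\tau=e_b-e_\rho\) for a rule of type (1) whose head is
in the start state.

\begin{lemma}\label{lem:rewriting}
In a closed sequence all moves are forward or all are backward. If
\(C_k\) is the number of closed sequences of length \(k\) with exactly one
marked move, then
\[
 f(n)=\sum_k\frac{C_k}{2kA},
\]
and \(C_k=0\) beyond a fixed polynomial in \(A\).
\end{lemma}

\begin{proof}
The arcs of an admissible word decompose into directed cycles, since
their sum is zero. For transitions to the right, the arcs between active
letters are \(\theta h'\), \(\theta\rho\) with \(\rho\) of type (2), and
\(\rho h'\) with \(\rho\) of type (3). For transitions to the left they
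are reversed. By (a), none of these arcs ends where another begins. Only
one arc of the word enters the active letters from a passive one. Hence
the arcs meeting active letters form a single walk with passive ends and
one or two active interior letters. In particular, at most one rule
letter \(\rho\) occurs, and then \(a\rho\) and \(\rho c\) each occur once.

Extend a closed sequence to all times by rotation. We first exclude
slides. The four arcs \(ab,bc,ab',b'c\) are distinct, because \(b\ne b'\),
each side of a rule has an active letter, and the only loop is blank.
While \(a\rho,\rho c\) are present, every move either removes them or is
a slide. Call the cyclic interval to the right of \(a\rho\) and to the
left of \(\rho c\) the inside, and the other interval the outside. A
slide moves an arc \(ab\) or \(bc\) to the inside, or an arc \(ab'\) or
\(b'c\) to the outside. No arc can return. There are thus only finitely
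many consecutive slides, and the pair is both created and removed.

Suppose it is created by a forward move, with empty inside. After a
slide, the inside consists of arcs \(ab,bc\) and never becomes empty
again. Removal then requires the outside to be empty, so the whole word
consists of \(a\rho,\rho c\) and copies of \(ab,bc\). If the pair is
created by a backward move, a slide leads in the same way to a word
consisting of \(a\rho,\rho c\) and copies of \(ab',b'c\). Neither word is
admissible. For type (1), it has an active letter outside the walk
\(a\rho c\). For types (2) and (3), the active letter among \(a,c\) has
only outgoing or only incoming arcs. So there are no slides.

The moves therefore occur in pairs, giving forward steps
\((ab,bc)\to(ab',b'c)\) and backward steps \((b'c,ab')\to(bc,ab)\).
Between steps, the active letters are a head alone, a transition alone,
or one of each. Forward steps of types (1), (2), (3) pass through these
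three cases cyclically, and backward steps do so in reverse. We show that
a forward step is followed by a forward step. By symmetry take a
transition to the right. Recall that every arc with an active letter
occurs at most once.

After a forward step of type (1), the word contains the adjacent pair
\((x\theta,\theta y)\). A backward step would need the same arcs adjacent
in the opposite order, which is impossible. The same argument applies
after a forward step of type (2). It also shows that a forward step of
type (3) cannot follow a backward step of type (3). It thus follows a
forward step of type (2), and produces three consecutive arcs
\((xx',x'h',h'z)\). By (a), a backward step would now be of type (3) for a
transition to the right. It would need an arc between passive letters
immediately after \(x'h'\), which is again impossible. By periodicity,
all steps have the same direction.

Reversing both time and the order of the entries in each word is a
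bijection between forward and backward closed sequences. It preserves the
vectors \(\tau\). It remains to count the forward ones. Call two adjacent
positions matched if the first arc ends where the second begins. A
forward move acts at matched positions and does not change which adjacent
positions are matched. In a closed sequence the set of matched pairs is
nonempty and invariant under rotation, so all pairs are matched. The
words are then cyclic words of letters, and six moves perform one
transition of the machine. By (c), every computation in (b) is
represented.

There are \(k\) choices for the time of the marked move. Starting at that
move, the sequence is a computation from the start state to its first
return. By (b) the tape is blank, and there are \(A\) positions for the
head. Thus \(C_k\) is \(2kA\) times the number of computations in (b) with
\(k/6\) transitions.
\end{proof}

\subsubsection{The choice of modes}

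Put \(\ell=3|\Gamma|+1\), which is odd. Take the \emph{leading symbols}
\[
 g,\quad g_a\ (a\in\Gamma),\quad h_i\ \bigl(1\le i\le\tfrac{\ell-1}2\bigr);
 \qquad
 g',\quad g'',\quad g_a'\ (a\in\Gamma),\quad
 h_i'\ \bigl(1\le i\le\tfrac{\ell+1}2\bigr),
\]
and further symbols \(\hat e_a\) for \(a\in\Gamma\). Give them positive
integer values that grow so fast that they satisfy no nontrivial integer
relation with coefficients of modulus at most \(20\). Choose the
\(\hat e_a\) divisible by \(4\), the unprimed leading symbols congruent to
\(2\) modulo \(4\), and the primed ones odd.

The \emph{inert} modes of \(\cX\) and \(\cY\) are the elements of
\[
 S_*=\{0\}\cup\{\pm h_i\},\qquad T_*=\{\pm h_i'\}.
\]
The \emph{working} modes of \(\cX\) are \(g\), the triples
\(g_a+i\hat e_a\) with \(i\in\{-1,0,1\}\), and their negatives. Those of
\(\cY\) are \(g',g''\), the triples \(g_a'+i\hat e_a\), and their
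negatives. There are no other modes. Any sufficiently large prime \(q\)
completes a mode system, which depends only on \(f\).

A nonempty set of nonzero modes of \(\cX\), distinct up to sign, has
nonzero sum. Indeed, a leading symbol can cancel only between two members
of a triple taken with opposite signs, and then a nonzero multiple of
\(\hat e_a\) remains. The same holds in \(\cY\). Call a line inert if its
label is \(S_*\) or \(T_*\). By \eqref{eq:conservation}, a line does not
change its label when it crosses an inert line.

For \(\sigma\in\{-1,0,1\}^\Gamma\), let \(S(\sigma)\) contain \(g\), and,
for each \(a\), the mode \(g_a+\sigma_a\hat e_a\) and the negatives of
the other two members of its triple. Define \(T(\tau)\) in the same way
from \(g',g''\) and the primed triples. Up to constants, the sums of these
sets are \(2\sum_a\sigma_a\hat e_a\) and \(2\sum_a\tau_a\hat e_a\).

\subsubsection{Prescribing the labels}

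Let \(A\) be a multiple of \(2q\), and let \(N>A\) satisfy
\(N\equiv1\pmod A\). Let \(\Lambda_0\) be generated by \((A,-1)\) and
\((N,0)\). Modulo \(\Lambda_0\) there is one vertical line and one
horizontal line, each with \(N\) edges. Consider the \(\Lambda_0\)-periodic
labellings by the sets \(\pm S(\sigma)\) and \(\pm T(\tau)\), with
\(\sigma,\tau\in\cE\). Multiply the weight of each by an indeterminate
\(x_\sigma\) or \(y_\tau\) for every edge modulo \(\Lambda_0\), and let
\(\Phi_{A,N}(x,y)\) be the sum.

\begin{lemma}\label{lem:labels}
Computing the polynomial \(\Phi_{A,N}\) reduces to computing the moments.
\end{lemma}

\begin{proof}
Consider the \(w\Lambda_0\)-periodic labellings with the following
content. Any \(w\) consecutive vertical lines carry, up to signs, one copy
of \(S(0)\) and \(w-1\) copies of \(S_*\) in total. Any \(w\) consecutive
horizontal lines carry one copy of \(T(0)\) and \(w-1\) copies of \(T_*\)
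in total. Let \(Z_w\) be their total weight.

For \(w\equiv1\pmod{2q}\) we can compute \(Z_w\). Put \(A'=A+2qwN\),
\(L=w(A'+1)\) and \(j=wN\). The conditions in \eqref{eq:moment} hold, and
the lattice of Lemma~\ref{lem:vertex} is \(w\Lambda_0\). The contents of
the lines have period \(w\) in both directions. The inventory made of
\(A'\) vertical periods and one horizontal period thus has moment
\(\mu Z_w\). The inventory made only of copies of \(S_*\) and \(T_*\) has
exactly one labelling. Its moment is \(\mu\kappa^{w^2N}\), where
\(\kappa=F(T_*,S_*)^2\). The quotient is \(\kappa^{-w^2N}Z_w\).

We next describe the dependence on \(w\). Divide every vertex weight by
\(\kappa\). A crossing of an inert line with an edge labelled \(S\) or
\(T\) then has weight
\[
 d(S)=F(T_*,S)^2/\kappa\qquad\text{or}\qquad d(T)=F(T,S_*)^2/\kappa,
\]
and a crossing of two inert lines has weight one. A line with no working
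mode is inert. So a period has \(r\) vertical and \(r'\) horizontal lines
that are not inert, where \(1\le r\le\ell\) and \(1\le r'\le\ell+1\).
Deleting the inert lines leaves a labelling with period lattice
\(\operatorname{diag}(r,r')\Lambda_0\), which we call the core.

To recover the labelling from its core, distribute \(w-r\) inert vertical
lines among the \(r+1\) gaps before, between and after the \(r\) lines of
a period, and do the same horizontally. An inert vertical line in gap
\(i\) contributes a product \(\alpha_i\) of factors \(d(T)\), taken over
\(N\) edges of every horizontal line of the core. An inert horizontal line
in gap \(i'\) contributes a product \(\alpha'_{i'}\) of factors \(d(S)\),
taken over \(N\) edges of every vertical line of the core. The normalized
weight of the core is therefore multiplied by
\begin{equation}\label{eq:insertion}
 \biggl([z^w]\frac{z^r}{\prod_{i=0}^r(1-\alpha_iz)}\biggr)
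 \biggl([z^w]\frac{z^{r'}}{\prod_{i'=0}^{r'}(1-\alpha'_{i'}z)}\biggr).
\end{equation}
Both fractions are proper. Hence
\(\kappa^{-w^2N}Z_w=\sum_\gamma p_\gamma(w)\gamma^w\) for all \(w\ge1\),
with \(\deg p_\gamma\le2\ell+1\) and \(\gamma=\alpha_i\alpha'_{i'}\). Each
\(\gamma\) is a product of at most \((2\ell+1)N\) numbers from a fixed
list. These products are positive, so distinct ones have distinct
\(2q\)th powers. Interpolation on \(w\equiv1\pmod{2q}\) gives all the
\(p_\gamma\) in polynomial time.

It remains to see what \(\gamma\) determines. Let \(m,m'\) both belong to
\(\cX\) or both to \(\cY\). Suppose \(m\) is a working mode, and \(m'\) is
zero or has a different leading symbol. The arguments of \(\delta\) in
\eqref{eq:F} are differences within \(\cX\), differences within \(\cY\),
and the numbers \(a-b\) and \(2a-2b\) with \(a\in\cX\), \(b\in\cY\). The
last two kinds involve exactly one primed leading symbol, whereas
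\(m-m'\) involves none or two. A difference within \(\cX\) or \(\cY\)
equals \(\pm(m-m')\) only for the pairs \(\{m,m'\}\) and \(\{-m,-m'\}\),
by comparison of coefficients. By \eqref{eq:independent}, the exponent of
\(\delta(m-m')\) in \(\gamma\) is well defined. It is twice the number of
edges, among those giving the factors of \(\gamma\), whose label contains
one of these two pairs. We use these counts in three steps.

First, they show whether some line of the core carries both a working and
an inert mode. If none does, then \(r=r'=1\), since the working modes of
a period fill exactly one line in each direction. In that case \(\gamma\)
has one factor for each edge of the core. Assume this from now on.

Second, compare the coefficients of the leading symbols in
\eqref{eq:conservation}. The signs of \(g,g',g''\), and the number of
positive signs in each triple, are constant along the lines. The counts
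for pairs containing \(g\) or \(g'\) therefore show whether \(g''\) has the
sign of \(g'\), and whether exactly one member of each triple has the sign
of \(g\), or of \(g'\) for a primed triple. This is the condition that all
labels have the form \(\pm S(\sigma)\), \(\pm T(\tau)\) with
\(\sigma,\tau\in\{-1,0,1\}^\Gamma\). Assume this as well.

Third, the counts now give the sum over the vertical edges of any function
of at most two coordinates of \(\sigma\). Let \(n_\pm\) be the number of
coordinates of \(\sigma\) equal to \(\pm1\). The function
\(n_+(n_+-1)+(n_+-n_-)^2\) is a sum of such functions. It is nonnegative
and vanishes exactly on \(\cE\). Each nonzero element of \(\cE\) is
recognized within \(\cE\) by two coordinates. The same applies to \(\tau\).

Thus \(\gamma\) determines whether the core is one of the labellings in
\(\Phi_{A,N}\), and if so it determines the monomial. Conversely the
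monomial determines \(\gamma\), since \(d(-S)=d(S)\) and \(d(-T)=d(T)\).
For \(r=r'=1\), the product \eqref{eq:insertion} is \(w^2\gamma^{w-1}\).
The coefficient of the monomial in \(\Phi_{A,N}\) is consequently
\(\kappa^N\gamma\,[w^2]p_\gamma\).
\end{proof}

\subsubsection{Recovering the closed sequences}

Given a large \(n\), choose a multiple \(A\) of \(2q\) with
\(n^e\le A<(n+1)^e\). The finitely many other values of \(f\) are stored
in the reduction. The sign of the label is constant on each of the two
lines modulo \(\Lambda_0\), and negating all labels preserves the weight.
So \(\Phi_{A,N}=2(\Phi^++\Phi^-)\), where \(\Phi^\pm\) uses the labels
\(S(\sigma)\) and \(\pm T(\tau)\). In \(\Phi^\pm\), the vertex condition is
\(\sigma\pm\tau=\sigma'\pm\tau'\).

Choose distinct odd primes \(p_a\ne q\) for \(a\in\Gamma\). For
\(\sigma\in\cS\) and \(\tau\in\cT\) put
\[
 \eta(\sigma)=2^{\varphi(\sigma)}\prod_ap_a^{\sigma_a},\qquad
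 F_\pm(\tau,\sigma)=\frac{F(\pm T(\tau),S(\sigma))}{F(T(0),S(\sigma))}.
\]
A word is admissible exactly when \(\prod_i\eta(\sigma_i)=2\). Substitute
\(x_\sigma=\eta(\sigma)^A/F(T(0),S(\sigma))^2\) for \(\sigma\in\cS\),
\(y_0=1\), and \(y_\tau=\eps c_\tau\) for \(0\ne\tau\in\cT\). The numbers
\(c_\tau\) will be chosen below. Set all other variables equal to zero.

The map \((x,y)\mapsto x+Ay\) identifies \(\Z^2/\Lambda_0\) with \(\Z_N\).
Horizontal edges add \(1\) and vertical edges add \(A\). Process the
vertices in this order, recording the label to the left of the current
vertex and the labels below it and below the next \(A-1\) vertices. This
gives \(\Phi^\pm=\tr\bigl((Q^\pm)^N\bigr)\), where \(Q^\pm\) has the
transitions
\[
 (\tau;\sigma_1,\ldots,\sigma_A)\longrightarrow
 (\tau';\sigma_2,\ldots,\sigma_A,\sigma_1'),
 \qquad \sigma_1\pm\tau=\sigma_1'\pm\tau',
\]
with weight
\(y_{\tau'}F_\pm(\tau,\sigma_1')F_\pm(\tau',\sigma_1)\prod_i\eta(\sigma_i)\).
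Here we have used that each vertical edge has two ends and remains in the
list for \(A\) steps.

Write \(Q^\pm=Q_0^\pm+\eps Q_1^\pm\), and let \(\cW\) be spanned by the
lists with \(\tau=0\). The operator \(Q_0^\pm\) maps the whole space into
\(\cW\), and acts on \(\cW\) as a rotation with positive weights. The
space is thus the direct sum of \(\cW\) and \(\ker Q_0^\pm\). Hence
\((Q_0^\pm)^A\) is diagonalizable, with nonzero eigenvalues
\[
 \prod_{i=1}^A\eta(\sigma_i)^AF_\pm(0,\sigma_i)^2 .
\]
For the minus sign, \(\delta(g-g')\) has exponent \(-2A\) in this product.
By \eqref{eq:independent}, the eigenvalue \(2^A\) does not occur. For the
plus sign \(F_+(0,\sigma)=1\), and the eigenspace of \(2^A\) is spanned by
the admissible words. Let \(\Pi\) be its spectral projection, and omit the
superscript \(+\).

On the admissible words \(Q_0=2R\), where \(R\) rotates one place to the
left. The projection \(\Pi\) commutes with \(Q_0\), and on \(\cW\) it is
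the coordinate projection. Following two transitions from an admissible
word gives \(\Pi Q_0Q_1=4R^2H_1\) on the image of \(\Pi\). Here \(H_1\) is
the sum of the moves \((\sigma_1,\sigma_2)\to(\sigma_1',\sigma_2')
=(\sigma_1-\tau,\sigma_2+\tau)\) at the first two positions, with weights
\begin{equation}\label{eq:move-weight}
 c_\tau\,F_+(\tau,\sigma_1)\,F_+(\tau,\sigma_2')\,
 \frac{\eta(\sigma_1')}{\eta(\sigma_1)} .
\end{equation}
It follows that \(\Pi Q_1=2RH_1\) on this space. The compression of
\([\eps]Q^A\) is therefore
\[
 \sum_{i=0}^{A-1}(2R)^{A-1-i}\,2RH_1\,(2R)^i=2^AH,
 \qquad H=\sum_{i=0}^{A-1}R^{-i}H_1R^i .
\]
The operator \(H\) is the weighted sum of all moves. Take \(N=Am+1\) in
Lemma~\ref{lem:labels}, and apply Lemma~\ref{lem:filter} with
\(U=Q^+\oplus Q^-\), \(M=U^A\) and \(\lambda=2^A\). This computes
\(\tr(H^kR)\) from the moments in time polynomial in \(A\) and \(k\). It is
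the total weight of the closed sequences of length \(k\).

Each nonzero \(\tau\in\cT\) has exactly one forward replacement
\((\sigma_1,\sigma_2)\to(\sigma_1',\sigma_2')\). Choose \(c_\tau\) so that
its weight \eqref{eq:move-weight} is \(\xi\) if \(\tau\) is marked, and is
one otherwise. The backward replacement for \(\tau\) is
\((\sigma_2',\sigma_1')\to(\sigma_2,\sigma_1)\). It has the same weight,
because \(\eta(\sigma_1)\eta(\sigma_2)=\eta(\sigma_1')\eta(\sigma_2')\). By
Lemma~\ref{lem:rewriting}, no other moves occur in closed sequences. Hence
\([\xi]\tr(H^kR)=C_k\). Interpolation in \(\xi\) gives \(C_k\), and the sum
in Lemma~\ref{lem:rewriting} gives \(f(n)\). \qed

\subsection{Proofs of Corollaries~\ref{cor:threshold} and~\ref{cor:classes}}

For at most three shifts, the permanent is a product over the connected
components of combinations of at most four explicit determinants
\cite{Anwar}. For fixed \(k\ge4\), hardness follows from
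Theorem~\ref{thm:four}, and the encoding at the start of its proof reduces
the problem to a function in \(\Pone\). If all such functions are
computable in polynomial time, then every unary language in NP is in P.
This is equivalent to \(\mathrm E=\mathrm{NE}\), see \cite{GOR}, and
padding gives \(\mathrm{EXP}=\mathrm{NEXP}\).

In Theorem~\ref{thm:four}, the shift zero occupies one ordinary diagonal
and each other shift occupies two. The matrix is thus Toeplitz with seven
nonzero diagonals. Reversing its columns gives a Hankel matrix with the
same permanent. Finally, the diamond lattice has two copies of \(\Z^3\) as
its vertex classes, with \(v\) in the first joined to \(v\), \(v+e_1\),
\(v+e_2\) and \(v+e_3\) in the second. Its quotient by the kernel of the
map \(\Z^3\to\Z_n\) given by \(s,t,u\) has the circulant as its weighted
biadjacency matrix. \qed

\begin{thebibliography}{99}

\bibitem{Anwar} M. F. Anwar, \emph{Closed formulas for the permanents of
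structured matrices}, arXiv:2611.17812.

\bibitem{Barahona} F. Barahona, \emph{On the computational complexity of
Ising spin glass models}, J. Phys. A \textbf{15} (1982), 3241--3253.

\bibitem{BCCR} A. Bernasconi, B. Codenotti, V. Crespi and G. Resta,
\emph{How fast can one compute the permanent of circulant matrices?},
Linear Algebra Appl. \textbf{292} (1999), 15--37.

\bibitem{CR} B. Codenotti and G. Resta, \emph{Computation of sparse
circulant permanents via determinants}, Linear Algebra Appl. \textbf{355}
(2002), 15--34.

\bibitem{DePoi} P. De Poi, E. Mezzetti, M. Micha{\l}ek, R. M.
Mir\'o-Roig and E. Nevo, \emph{Circulant matrices and Galois--Togliatti
systems}, arXiv:1808.08387.

\bibitem{GL} A. Galluccio and M. Loebl, \emph{On the theory of Pfaffian
orientations. II. \(T\)-joins, \(k\)-cuts, and duality of enumeration},
Electron. J. Combin. \textbf{6} (1999), R7.

\bibitem{GOR} J. Goldsmith, M. Ogihara and J. Rothe, \emph{Tally NP sets
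and easy census functions}, arXiv:cs/9809002.

\bibitem{GLW} M. J. Golin, Y. C. Leung and Y. Wang, \emph{Permanents of
circulants: a transfer matrix approach}, arXiv:0708.0907.

\bibitem{GI} D. Gottesman and S. Irani, \emph{The quantum and classical
complexity of translationally invariant tiling and Hamiltonian problems},
arXiv:0905.2419.

\bibitem{Istrail} S. Istrail, \emph{Statistical mechanics,
three-dimensionality and NP-completeness. I}, Proc. 32nd ACM Symposium on
Theory of Computing (2000), 87--96.

\bibitem{Kaufman} B. Kaufman, \emph{Crystal statistics. II. Partition
function evaluated by spinor analysis}, Phys. Rev. \textbf{76} (1949),
1232--1243.

\bibitem{LLQS} J. Li, Y. Li, Y. Qi and H.-Y. Sun, \emph{Differential
transcendence and non-holonomicity of the three-dimensional Ising model},
arXiv:2612.02396.

\bibitem{LLQS2} J. Li, Y. Li, Y. Qi and H.-Y. Sun, \emph{An exact solution
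to the three-dimensional Ising model: the arithmetic construction},
arXiv:2612.31314.

\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, \emph{Two soluble models
of an antiferromagnetic chain}, Ann. Physics \textbf{16} (1961), 407--466.

\bibitem{Minc} H. Minc, \emph{Recurrence formulas for permanents of
\((0,1)\)-circulants}, Linear Algebra Appl. \textbf{71} (1985), 241--265.

\bibitem{Onsager} L. Onsager, \emph{Crystal statistics. I. A
two-dimensional model with an order-disorder transition}, Phys. Rev.
\textbf{65} (1944), 117--149.

\bibitem{Ovchinnikov} A. A. Ovchinnikov, \emph{Formfactors and functional
form of correlators in the XX spin chain}, arXiv:math-ph/0311050.

\bibitem{PY} I. Pak and J. Yang, \emph{The complexity of generalized
domino tilings}, arXiv:1305.2154.

\bibitem{Tu} Z. C. Tu, \emph{Cyclotomic resonances and generic
non-D-finiteness of the three-dimensional Ising model}, arXiv:2611.37518.

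\bibitem{Valiant} L. G. Valiant, \emph{The complexity of enumeration and
reliability problems}, SIAM J. Comput. \textbf{8} (1979), 410--421.

\bibitem{Washington} L. C. Washington, \emph{Introduction to cyclotomic
fields}, 2nd ed., Springer, 1997.

\bibitem{Wrochna} M. Wrochna, \emph{Reconfiguration in bounded bandwidth
and tree-depth}, J. Comput. System Sci. \textbf{93} (2018), 1--10.

\end{thebibliography}

\end{document}
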